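\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\B}{\mathsf B}
\newcommand{\E}{\mathsf E}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\Hess}{\mathcal H(X_0,H)}
\newcommand{\bx}{\mathbf x}
\newcommand{\bt}{\mathbf t}
\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\bn}{\boldsymbol\nu}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}

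\begin{document}

\title[From Schubert to Hessenberg varieties]{Hodge theory of a deformation from Schubert cohomology to regular nilpotent Hessenberg cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We deform the intersection cohomology of every Schubert variety, in all Lie types, along a real parameter $t\geq 0$. When the Schubert variety is smooth, the fiber at $t=1$ is the cohomology ring of a regular nilpotent Hessenberg variety. Every regular nilpotent Hessenberg variety of type $A$ arises in this way, so a conjecture of Reiner, which is false as stated, holds up to flat deformation. Our main result is that hard Lefschetz and the Hodge--Riemann relations hold for every $t$ and every strictly dominant weight. For $t\neq1$ we prove this for the Soergel bimodules of all finite Coxeter groups. The proof transports the Hodge--Riemann relations along a gradient flow and across the walls of the Weyl chambers.
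\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Regular nilpotent Hessenberg varieties are subvarieties of the flag variety $G/B$ that depend on a subspace $H$ of the Lie algebra $\mathfrak g$ \cite{DPS}. They include the Peterson variety and $G/B$ itself. They are usually singular, yet their cohomology behaves like that of a smooth Schubert variety. In type $A$ each of them has the same Betti numbers as one of the smooth Schubert varieties studied by Ding \cite{Din}.

Insko--Tymoczko \cite{IT} paved these varieties by affines in all Lie types and proved that the homology of the Peterson variety injects into that of $G/B$. Part of their motivation was Reiner's conjecture that the Hessenberg variety and Ding's variety have the same cohomology ring, namely the ring studied in \cite{MT}. They also asked how the two varieties are related. Abe--Harada--Horiguchi--Masuda later computed the ring in type $A$ and found that the conjecture fails already for Peterson varieties \cite{AHHM1,AHHM2}. Abe--Horiguchi--Masuda--Murai--Sato computed the ring in all types. They proved that it has the \emph{K\"ahler package}: Poincar\'e duality, hard Lefschetz and the Hodge--Riemann relations \cite{AHMMS}.

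This paper shows that the two rings are fibers of one family, and that the K\"ahler package holds along the whole family. The family is easy to describe for a smooth Schubert variety $X_w$. Consider the weighted sum of Richardson classes
\begin{equation}\label{eq:gamma}
\gamma_t(w)=\sum_{v\,:\,\ell(vw)=\ell(v)+\ell(w)} t^{\ell(v)}\,[X^v\cap X_{vw}]
\end{equation}
and the ring $M_t(w)=H^*(G/B,\RR)/\Ann\gamma_t(w)$. Theorem \ref{thm:deform} says that these rings form a flat family for $t\geq0$. The fiber at $t=0$ is $H^*(X_w)$, and the fiber at $t=1$ is the cohomology of the regular nilpotent Hessenberg variety determined by the tangent space of $X_w$. The geometry behind the family is a single variety of pairs of flags. Its class restricts to the Schubert class on a fiber of $G/B\times G/B\to G/B$, and to the Hessenberg class on the diagonal. Corollary \ref{cor:A} gives explicit equations in type $A$.

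For singular $X_w$ we define $M_t(w)$ from the Soergel bimodule, so that $M_0(w)$ is the intersection cohomology of $X_w$. Our main results are Theorems \ref{thm:main} and \ref{thm:all}. They show that $M_t(w)$ has the K\"ahler package for \emph{every} $w$, \emph{every} real $t\geq0$ and \emph{every} strictly dominant weight, with Betti numbers independent of $t$. For $t\neq1$ this holds for all finite Coxeter groups. For $t\ne0,1$ it also holds for products of arbitrarily many Soergel bimodules. As an application, Corollary \ref{cor:lc} proves that the intersection numbers of the cycles \eqref{eq:gamma} are log-concave.

Some fibers of this family are known. The case $t=0$ is the Hodge theory of Soergel modules of Elias--Williamson \cite{EW14}, which we use as an input. The case $t=1$ follows from classical Hodge theory on Lusztig varieties, whose relation to Hessenberg varieties was developed by Abreu--Nigro and Brosnan--Hong--Lee \cite{AN,BHL25,BHL26}. When $t$ is a prime power, $\gamma_t(w)$ is the class of a Deligne--Lusztig variety \cite{Kim}. For the Peterson variety of type $A$ the family is the $q$-Klyachko algebra of Nadeau--Tewari \cite{NT}. Liu proved its K\"ahler package for positive rational $q$ using toric orbifolds \cite{Liu}; see also Ito's work on the corresponding Deligne--Lusztig variety \cite{Ito}. Liu's theorem is the closest earlier result that we know.

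For general $w$ and $t$ we know no projective variety with cohomology $M_t(w)$. The induction of Elias--Williamson does not apply either. It writes the Lefschetz operator as a positive combination of boundary divisors, and this is no longer possible in general when $t>0$. For the longest element in type $A_2$, for instance, the cone of such combinations shrinks to a ray as $t$ tends to $1$. We show instead that the Hodge--Riemann relations persist when boundary divisors are \emph{added} to a Lefschetz operator. Subtracting suitable boundary divisors defines a linear flow on weights. It is a version of the gradient flow with which He--Nie studied minimal length elements in conjugacy classes \cite{HN}. Each time the flow crosses a wall, the Coxeter group elements undergo a cyclic shift. Either their total length eventually drops, or the weight eventually becomes a positive combination of boundary divisors. In both cases induction applies.

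Our results have two limitations. We do not treat $t=1$ for noncrystallographic groups. Outside type $A$, we reach only those Hessenberg spaces that come from tangent spaces of smooth Schubert varieties.

The paper is organized as follows. Section \ref{sec:back} collects the results that we quote. Section \ref{sec:twist} defines the twisted modules and computes their Betti numbers for $t\neq 1$. Section \ref{sec:wall} constructs the boundary maps and proves the wall-crossing result, Proposition \ref{prop:wall}. Section \ref{sec:flow} introduces the flow and proves Theorem \ref{thm:main}. Section \ref{sec:hess} treats $t=1$ and gives the applications.

\section{Background}\label{sec:back}

\subsection{Notation}
Let $W$ be a finite Coxeter group acting by reflections on a Euclidean space $V$. Write $\alpha_s\in V$ for the simple roots, $\Phi^+$ for the positive roots and $w_0$ for the longest element. Put
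\[\Phi_w=\{\beta\in\Phi^+ : w^{-1}\beta<0\},\qquad
\A=\{\lambda\in V:\langle\lambda,\alpha_s^\vee\rangle>0\text{ for all }s\}.\]
The weights in $\A$ are called \emph{strictly dominant}.

Let $R=\operatorname{Sym}V$, with $V$ in degree $2$, and let $C=R/(R^W_+)$ be the coinvariant algebra. The divided differences $\partial_sf=(f-sf)/\alpha_s$ compose along reduced words to give operators $\partial_w$. The ring $R$ is free over $R^W$, and $(f,g)\mapsto\partial_{w_0}(fg)$ is a perfect pairing over $R^W$ for which each $\partial_s$ is self-adjoint \cite{Hil}. All cohomology has real coefficients.

\subsection{Background on K\"ahler operators}
A \emph{space of weight $n$} is a finite-dimensional graded real vector space $M$, concentrated in degrees congruent to $n$ modulo $2$, with a nondegenerate symmetric form that pairs $M^{-k}$ with $M^k$. Put $\epsilon_k=(-1)^{(n-k)/2}$.

\begin{definition}
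A self-adjoint operator $L$ of degree $2$ on $M$ satisfies \emph{hard Lefschetz} if $L^k:M^{-k}\to M^k$ is bijective for all $k\geq0$. It is \emph{K\"ahler} if it also satisfies the \emph{Hodge--Riemann relations}: $\epsilon_k(a,L^ka)>0$ for all nonzero $a\in M^{-k}$ with $L^{k+1}a=0$.
\end{definition}

We use the following standard facts freely. Being K\"ahler is an open condition on the form and the operator. If hard Lefschetz holds throughout a connected continuous family and one member is K\"ahler, then all members are. An orthogonal sum is K\"ahler if and only if each summand is. If $L$ and $L'$ are K\"ahler then so is $L\otimes1+1\otimes L'$, and the weights add.

\subsection{Background on Soergel bimodules}
We follow \cite{EW14,EW21}. Write $\B\B'$ for $\B\otimes_R\B'$. Let $\B_s=R\otimes_{R^s}R$, graded so that $1\otimes1$ has degree $-1$. Soergel bimodules are the sums of shifts of summands of products $\B_{s_1}\cdots\B_{s_\ell}$. They are free over $R$ on each side, and $R^W$ acts in the same way on both sides. Up to shift, the indecomposable ones are indexed by $W$. The bimodule $\B_x$ is a summand of the product given by any reduced word for $x$, and its lowest degree is $-\ell(x)$.

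A \emph{form} on $\B$ is a symmetric graded pairing $\B\times\B\to R$ that is bilinear and perfect for the right action and satisfies $\langle fa,b\rangle=\langle a,fb\rangle$. Every bimodule map $\phi$ between bimodules with forms has an adjoint bimodule map $\phi^*$ of the same degree. The forms on $\B_s$ and on products are
\[\langle f\otimes g,f'\otimes g'\rangle=\partial_s(ff')gg',\qquad
\langle a\otimes a',b\otimes b'\rangle=\big\langle\langle a,b\rangle a',b'\big\rangle .\]
By restriction $\B_x$ receives a form, which is independent of all choices up to a positive scalar \cite[Section 2.3]{EW21}.

Let $\pi:\B_s\to R$ be multiplication. It has degree $1$, and $\pi^*(1)=\frac12(\alpha_s\otimes1+1\otimes\alpha_s)$. For $b\in\B_s$ and $\mu\in V$ one computes
\begin{equation}\label{eq:pi}
\pi\pi^*=\alpha_s,\qquad \pi^*\pi\, b=\tfrac12(\alpha_sb+b\alpha_s),\qquad
\mu b-b\,s(\mu)=\langle\mu,\alpha_s^\vee\rangle\,\pi^*\pi\, b.
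\end{equation}

A bimodule with a form is \emph{positive of weight $n$} if it is an orthogonal sum of bimodules $\B_z$ with $n-\ell(z)\in2\mathbb Z_{\geq0}$, each carrying a positive multiple of $(-1)^{(n-\ell(z))/2}$ times its usual form.

\begin{fact}[{Elias--Williamson \cite{EW14}, \cite[Section 2]{EW21}}]\label{fact:EW}
Let $x,y\in W$.
\begin{enumerate}
\item There are no nonzero maps $\B_x\to\B_y$ of negative degree. The maps of degree zero are the scalars if $x=y$, and are zero otherwise.
\item If $xs>x$ then $\B_x\B_s$ is positive of weight $\ell(x)+1$. It is the sum of $\B_{xs}$ and bimodules $\B_z$ with $\ell(z)<\ell(x)$. If $xs<x$ then $\B_x\B_s\cong\B_x(1)\oplus\B_x(-1)$. The same statements hold for $\B_s\B_x$.
\item Left multiplication by any $\lambda\in\A$ is K\"ahler on the space $\overline{\B}_x=\B_x\otimes_R\RR$ of weight $\ell(x)$. In terms of Kazhdan--Lusztig polynomials,
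\[\sum_i\dim\overline{\B}_x^{\,2i-\ell(x)}q^i=\sum_{z\leq x}q^{\ell(z)}P_{z,x}(q).\]
\end{enumerate}
\end{fact}

\subsection{Background on Hessenberg varieties}
Suppose that $W$ is the Weyl group of a connected complex reductive group $G$ with Borel subgroup $B$. Identify $C$ with $H^*(G/B)$ so that strictly dominant weights are ample. Let $X_w=\overline{BwB/B}$ and $X^v=\overline{B^-vB/B}$.

A \emph{Hessenberg space} is a $B$-stable subspace $H$ with $\mathfrak b\subseteq H\subseteq\mathfrak g$. Fix a regular nilpotent $X_0\in\mathfrak g$. The \emph{regular nilpotent Hessenberg variety} is
\[\Hess=\{gB:\operatorname{Ad}(g^{-1})X_0\in H\}.\]

\begin{fact}[\cite{AHMMS}]\label{fact:AHMMS}
Restriction $H^*(G/B)\to H^*(\Hess)$ is surjective. Its kernel is the annihilator of the product of the weights of $\mathfrak g/H$, that is, of the Euler class of $G\times_B(\mathfrak g/H)$.
\end{fact}

\section{Twisted Soergel modules}\label{sec:twist}

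In this section we define the deformation. Our induction needs cyclic sequences of bimodules, with a parameter in each gap, so we work in that generality from the start. The definition imitates the Lefschetz trace formula for a Frobenius map, with the size of the field replaced by a real number. Traces twisted by the grading also appear in link homology \cite{BPW}.

\subsection{Essential definitions}
For $t\geq0$ let $F_t$ be the operator on $C$ that multiplies $C^{2k}$ by $t^k$. Given elements $a,b$ of a Soergel bimodule with a form, define
\[K_{a,b}:R\to R,\qquad f\mapsto\langle fa,b\rangle .\]
This map is $R^W$-linear, so it acts on $C$. Directly from the definitions,
\begin{equation}\label{eq:K}
K_{fa,b}=K_{a,b}\circ f,\qquad K_{af,b}=f\circ K_{a,b},\qquad
K_{a\otimes a',\,b\otimes b'}=K_{a',b'}\circ K_{a,b}.
\end{equation}

\begin{definition}
Let $\E_1,\dots,\E_m$ be Soergel bimodules with forms, and let $\bt\in\RR_{\geq0}^m$. The \emph{twisted Soergel module} $M_\bt(\E_1,\dots,\E_m)$ is the quotient of $\E_1\otimes_\RR\cdots\otimes_\RR\E_m$ by the radical of the symmetric form
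\begin{equation}\label{eq:form}
(a_1\otimes\cdots\otimes a_m,\ b_1\otimes\cdots\otimes b_m)
=\tr\big(F_{t_m}K_{a_m,b_m}\cdots F_{t_1}K_{a_1,b_1}\mid C\big).
\end{equation}
For $\bl\in V^m$, let $L(\bl)$ be the sum over $i$ of left multiplication by $\lambda_i$ on the $i$th factor. We call $\bt$ \emph{admissible} if all $t_i>0$ and $t_1\cdots t_m\neq1$.
\end{definition}

The form pairs opposite degrees, and the operators $L(\bl)$ are self-adjoint and commute. Since $K_{\phi a,b}=K_{a,\phi^*b}$, a bimodule map $\phi$ on one factor and its adjoint induce adjoint maps of twisted modules, which commute with $L(\bl)$. We denote the induced maps by the same letters. Orthogonal sums of bimodules give orthogonal sums of twisted modules.

Read indices modulo $m$. From \eqref{eq:K} and $F_t\lambda=t\lambda F_t$ we obtain, for $\lambda\in V$,
\begin{equation}\label{eq:gap}
\text{($\lambda$ on the right of $\E_i$)}\;=\;t_i\cdot\text{($\lambda$ on the left of $\E_{i+1}$)}.
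\end{equation}
So we picture the bimodules on a circle, with $t_i$ and $\lambda_{i+1}$ in the gap between $\E_i$ and $\E_{i+1}$.

When all $t_i=0$, the trace \eqref{eq:form} is the product of the constant terms of the $\langle a_i,b_i\rangle$. Thus, as spaces with forms,
\begin{equation}\label{eq:zero}
M_{\mathbf 0}(\E_1,\dots,\E_m)=\overline{\E}_1\otimes\cdots\otimes\overline{\E}_m,\qquad\text{where }\overline\E=\E\otimes_R\RR .
\end{equation}
For $\bx\in W^m$ we abbreviate $M_\bt(\B_\bx)=M_\bt(\B_{x_1},\dots,\B_{x_m})$ and $\ell(\bx)=\sum\ell(x_i)$.

\subsection{Symmetries}

\begin{lemma}\label{lem:sym}
The following operations preserve the twisted module, and preserve its form up to a positive scalar.
\begin{enumerate}
\item Rotating the circle.
\item Replacing two adjacent factors $\E_i,\E_{i+1}$ by $\E_i\E_{i+1}$, when $t_i=1$.
\item Replacing $(t_{i-1},t_i)$ by $(t_{i-1}/c,\,ct_i)$, where $c>0$ and $m\geq2$.
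\item Replacing $(\B_{x_1},\dots,\B_{x_m})$ by $(\B_{x_m^{-1}},\dots,\B_{x_1^{-1}})$ and inverting the parameter in each gap, when all $t_i>0$.
\end{enumerate}
In (1), (3) and (4), a weight acting in a gap becomes a positive multiple of that weight acting in the corresponding gap. The multiple does not depend on the bimodules.
\end{lemma}

\begin{proof}
Part (1) is the cyclic invariance of the trace, and (2) follows from \eqref{eq:K}. For (3), multiply the elements of degree $j$ in $\E_i$ by $c^{j/2}$. This replaces $K_{a_i,b_i}$ by $F_cK_{a_i,b_i}F_c^{-1}$.

For (4), regard $\B_{s_1}\cdots\B_{s_\ell}=R\otimes_{R^{s_1}}\cdots\otimes_{R^{s_\ell}}R$ as a ring. If $ab=f_0\otimes\cdots\otimes f_\ell$ then
\begin{equation}\label{eq:BS}
K_{a,b}=f_\ell\circ\partial_{s_\ell}\circ\cdots\circ f_1\circ\partial_{s_1}\circ f_0 .
\end{equation}
Hence reversing the tensor factors replaces $K_{a,b}$ by its transpose for the pairing $\partial_{w_0}(fg)$. For a reduced word, this reversal carries $\B_x$ to a copy of $\B_{x^{-1}}$. The transpose of $F_t$ is $t^{\ell(w_0)}F_{1/t}$. Now transpose the product in \eqref{eq:form}. The claim about weights follows from \eqref{eq:gap}.
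\end{proof}

\subsection{Betti numbers}

\begin{proposition}\label{prop:rank}
If $\bt$ is admissible, then $M_\bt(\E_1,\dots,\E_m)$ has the same graded dimension as $\overline{\E}_1\otimes\cdots\otimes\overline{\E}_m$. For a single bimodule and any $t\geq0$ with $t\neq1$,
\[M_t(\E)=\E\,/\operatorname{span}\{b\lambda-t\lambda b: b\in\E,\ \lambda\in V\}.\]
\end{proposition}

\begin{proof}
Lemma \ref{lem:sym}(2) and (3) reduce us to $m=1$. The ring $D=R\otimes_{R^W}R$ is finite and free over its right copy of $R$. So $\E$ is a maximal Cohen--Macaulay $D$-module, and $\omega=\Hom_R(D,R)=\End_{R^W}(R)$ is a canonical module for $D$. The module $\omega$ is free of rank one, with generator $\partial_{w_0}$. The pairing $K$ is the isomorphism
\[\E\cong\Hom_R(\E,R)=\Hom_D(\E,\omega).\]

Let $J\subset D$ be the ideal generated by the elements $1\otimes\lambda-t\lambda\otimes1$, where $\lambda$ runs over a basis of $V$. Since $t^k\neq1$ for $k>0$, we have $D/J=C$. These generators therefore form a system of parameters, and so a regular sequence on $\E$. Hence $\E/J\E$ has the graded dimension of $\overline\E$. Duality for maximal Cohen--Macaulay modules commutes with reduction modulo a regular sequence \cite[Section 3.3]{BH}, so $K$ induces
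\[\E/J\E\cong\Hom_C(\E/J\E,\ \omega/J\omega).\]

The $C$-module $\omega/J\omega$ is free on one generator of degree $-2\ell(w_0)$. Its socle is thus its one-dimensional part of degree zero. The functional $\phi\mapsto\tr(F_t\phi\mid C)$ vanishes on $J\omega$ and is positive on the identity. So it is nonzero on the socle, and hence on every nonzero submodule. It follows that \eqref{eq:form} is nondegenerate on $\E/J\E$.
\end{proof}

\section{Boundary maps and wall crossing}\label{sec:wall}

We now build the tools for the induction. The first controls how a family of K\"ahler operators can degenerate. The second plays the role of restriction to boundary divisors. We then combine them to pass from one Weyl chamber to the next.

\subsection{Degenerations of K\"ahler operators}

\begin{lemma}\label{lem:deg}
Let $L_\tau$, for $0\leq\tau<\delta$, be a smooth family of commuting self-adjoint operators of degree $2$ on a space $M$ of weight $n$. Suppose that $L_\tau$ is K\"ahler for $\tau>0$ and that $L_0$ is not. Put $D=-\frac{d}{d\tau}L_\tau|_{\tau=0}$. Then there are $k\geq1$ and a nonzero $a\in M^{-k}$ such that
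\[L_0^ka=0\qquad\text{and}\qquad\epsilon_k(a,L_0^{k-1}Da)\leq0 .\]
\end{lemma}

\begin{proof}
Hard Lefschetz must fail for $L_0$. Take the largest $k$ for which $L_0^k$ kills a nonzero $a\in M^{-k}$. Then $L_\tau^{k+2}:M^{-k-2}\to M^{k+2}$ is invertible at and near $\tau=0$. Put
\[b_\tau=(L_\tau^{k+2})^{-1}L_\tau^{k+1}a,\qquad p_\tau=a-L_\tau b_\tau .\]
Then $b_\tau=O(\tau)$ and $L_\tau^{k+1}p_\tau=0$. For $\tau>0$ the Hodge--Riemann relations give
\[\epsilon_k(a,L_\tau^ka)=\epsilon_k(p_\tau,L_\tau^kp_\tau)+\epsilon_k(b_\tau,L_\tau^{k+2}b_\tau)\geq-O(\tau^2).\]
The left side equals $-k\tau\,\epsilon_k(a,L_0^{k-1}Da)+O(\tau^2)$, and the claim follows.
\end{proof}

We will play this against an observation familiar from \cite{McM,EW14}. Let $d:M\to M'$ be a map of degree $1$ to a space of weight $n-1$. Suppose that $L$ acts on both spaces, commutes with $d$, and is K\"ahler on $M'$. If $a\in M^{-k}$ and $L^ka=0$, then $da$ has degree $-(k-1)$ and is killed by $L^k$. Therefore
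\begin{equation}\label{eq:pos}
\epsilon_k(a,L^{k-1}d^*da)=\epsilon_k(da,L^{k-1}da)\geq0,\quad\text{with equality only if }da=0.
\end{equation}

\subsection{Boundary maps}

\begin{lemma}\label{lem:split}
Suppose $zs<z$, and write $\pi$ for $1\otimes\pi:\B_z\B_s\to\B_z$. There is a map $\iota:\B_z\to\B_z\B_s$ of degree $-1$ such that
\[\pi\iota=1,\qquad\iota^*\iota=0,\qquad\B_z\B_s=\iota\B_z\oplus\pi^*\B_z .\]
The same holds for $\B_s\B_z$ if $sz<z$.
\end{lemma}

\begin{proof}
Let $\iota$ be the inclusion of the summand $\B_z(1)$. Its image contains the lowest degree part of $\B_z\B_s$, and $\pi$ is surjective, so $\pi\iota\neq0$. By Fact \ref{fact:EW}(1) we may rescale $\iota$ so that $\pi\iota=1$, and $\iota^*\iota=0$ because it has degree $-2$. The Gram matrix of $(\iota,\pi^*)$ is now $\left(\begin{smallmatrix}0&1\\1&\alpha_s\end{smallmatrix}\right)$, which is invertible. So $(\iota,\pi^*)$ is injective, and it is bijective by comparing graded dimensions.
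\end{proof}

The next lemma is a version of the factorization through Rouquier complexes in \cite[Section 6]{EW14}. We prove it in the form that we need.

\begin{lemma}\label{lem:bdry}
Let $x\in W$, and let $\mu\in V$ satisfy $\langle\mu,\beta^\vee\rangle>0$ for all $\beta\in\Phi_x$. There are a positive bimodule $\E$ of weight $\ell(x)-1$ and a map $d:\B_x\to\E$ of degree $1$ with the following properties.
\begin{enumerate}
\item $d^*d\,b=\mu b-b\,x^{-1}(\mu)$ for all $b\in\B_x$.
\item The cokernel of $d^*$ is generated in degree $-\ell(x)$, and $\lambda b=b\,x^{-1}(\lambda)$ holds in it for all $\lambda\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x=e$ take $\E=0$. Otherwise write $x=vs>v$, so that $\Phi_x=\Phi_v\cup\{v\alpha_s\}$. Then $c=\langle v^{-1}\mu,\alpha_s^\vee\rangle$ is positive. By induction we have a map $d_v:\B_v\to\bigoplus\B_z$ for $v$ and $\mu$. Denote its components by $d_z$, allowing repeated indices $z$. Restrict the map
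\[\tilde d=\big((d_z\otimes1)_z,\ \sqrt c\,\pi\big):\B_v\B_s\longrightarrow\bigoplus\B_z\B_s\ \oplus\ \B_v\]
to the orthogonal summand $\B_x$. It satisfies (1) by \eqref{eq:pi}. It satisfies (2) because the cokernel of its adjoint is a quotient of $\operatorname{coker}(d_v^*)\otimes_R(\B_s/\pi^*R)$.

The summand $\B_v$ and the summands $\B_z\B_s$ with $zs>z$ are positive of weight $\ell(x)-1$. We show that the others can be discarded. Suppose $zs<z$, and decompose $\B_z\B_s$ as in Lemma \ref{lem:split}. The component of $(d_z\otimes1)|_{\B_x}$ along $\pi^*$ is a map $\B_x\to\B_z$ of degree zero, so it vanishes. Hence
\begin{equation}\label{eq:factor}
d_z\otimes1=\iota\,\pi\,(d_z\otimes1)=\iota\,d_z\,\pi\qquad\text{on }\B_x .
\end{equation}
Since $\iota^*\iota=0$, this component contributes nothing to $\tilde d^*\tilde d$. Since it factors through $\pi$, the image of its adjoint lies in the image of the adjoint of $\pi|_{\B_x}$. So deleting it changes neither (1) nor (2).
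\end{proof}

\subsection{Crossing a wall}
For admissible $\bt$ and $\bx\in W^m$, the module $M_\bt(\B_\bx)$ is a space of weight $\ell(\bx)$. Define the open set
\[\K(\bx)=\{\bl\in\A^m: L(\bl)\text{ is K\"ahler on }M_\bt(\B_\bx)\}.\]
We will prove that $\K(\bx)=\A^m$ by induction on $\ell(\bx)$. The case $\ell(\bx)=0$ holds because the module is then $\RR$ with a positive form. Until the end of Section \ref{sec:flow} we fix $n\geq1$ and assume
\begin{equation}\label{eq:IH}
\K(\bx)=\A^m\ \text{ for all $m$, all admissible $\bt$ and all $\bx\in W^m$ with $\ell(\bx)<n$.}
\end{equation}
By taking orthogonal sums, the same then holds for any sequence of positive bimodules of total weight less than $n$.

\begin{proposition}\label{prop:wall}
Let $m\geq2$ and $\ell(\bx)=n$, and put $\bx'=(x_1s,sx_2,x_3,\dots,x_m)$. Let $\bl\in V^m$ satisfy $\langle\lambda_2,\alpha_s^\vee\rangle=0$, with every other pairing between a $\lambda_i$ and a simple coroot positive. Suppose that either
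\begin{enumerate}
\item[(a)] $\ell(\bx')<n$, or
\item[(b)] $\ell(\bx')=n$ and $\bl$ lies in the closure of $\K(\bx')$.
\end{enumerate}
Then $\bl$ lies in the closure of $\K(\bx)$.
\end{proposition}

\begin{proof}
In both cases $x_1s<x_1$ or $sx_2<x_2$. By Lemma \ref{lem:sym} we may assume that $v=x_1s<x_1$ and that $t_1=1$. Write $y=x_2$ and $\alpha=\alpha_s$. Dots will stand for the remaining factors and their weights. Consider
\[N=M(\B_v,\B_s,\B_y,\dots),\]
with parameter $1$ in both gaps next to $\B_s$. For $p,q\in\RR$ and $\bn\in V^m$ with $s\nu_2=\nu_2$, put
\[L(\bn,p,q)=L\big(\nu_1,\ \tfrac12(\nu_2+p\alpha),\ \tfrac12(\nu_2+q\alpha),\ \nu_3,\dots\big).\]
We use only triples very close to $(\bl,0,0)$. For these, the displayed weights are strictly dominant when $p,q>0$. Since $\nu_2$ acts in the same way on both sides of $\B_s$, we have
\begin{align}
L(\bn,p,0)&=L(\nu_1,\nu_2+\tfrac p2\alpha,\dots)\quad\text{on }N=M(\B_v,\B_s\B_y,\dots),\label{eq:q0}\\
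L(\bn,0,q)&=L(\nu_1,\nu_2+\tfrac q2\alpha,\dots)\quad\text{on }N=M(\B_v\B_s,\B_y,\dots).\label{eq:p0}
\end{align}
We find a K\"ahler operator near the face $q=0$, and then move it to the face $p=0$.

\smallskip\noindent\textbf{Step 1.} \emph{There are K\"ahler operators $L(\bn,p,q)$ with $p,q>0$ and $(\bn,p,q)$ arbitrarily close to $(\bl,0,0)$.}

In case (b) we have $sy>y$. Choose $\bn$ and $p>0$ so that the weight in \eqref{eq:q0} lies in $\K(\bx')$. By Fact \ref{fact:EW}(2) and \eqref{eq:IH}, the operator $L(\bn,p,0)$ is K\"ahler on $N$. It remains so for small $q>0$.

In case (a) we have $sy<y$. Fix a small $p>0$ and put $L_0=L(\bl,p,0)$. Lemma \ref{lem:split} gives $N=\iota M'\oplus\pi^*M'$, where $M'=M(\B_v,\B_y,\dots)$. The weight in \eqref{eq:q0} acts on $M'$ as an operator that we also call $L_0$, and it is K\"ahler by \eqref{eq:IH}. By \eqref{eq:pi} we have $L(\bl,p+q,q)=L_0+q\pi^*\pi$. In the coordinates $(a,b)\mapsto\iota a+q\pi^*b$, this operator and $q^{-1}$ times the form are
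\[(a,b)\mapsto(L_0a,\ L_0b+a+q\alpha b)\qquad\text{and}\qquad(a,b')+(b,a')+q(b,\alpha b').\]
At $q=0$ these formulas describe the tensor product of $M'$ with $H^*(\mathbb P^1)$, which is K\"ahler of weight $n$. So the operator is K\"ahler for small $q>0$.

\smallskip\noindent\textbf{Step 2.} \emph{Moving to the face $p=0$.}

Fix $\mu\in\A$ and put $c=\langle v^{-1}\mu,\alpha^\vee\rangle>0$. Let $d_v=(d_z):\B_v\to\bigoplus\B_z$ be given by Lemma \ref{lem:bdry}. Take a K\"ahler operator from Step 1, and define on $N$
\[D=d_v^*d_v+\tfrac c2\,\pi^*\pi,\qquad L_\tau=L(\bn,p,q)+\tau D\quad\text{for }0\leq\tau\leq 2p/c .\]
Write $v^{-1}\mu=\mu'+\frac c2\alpha$, so that $s\mu'=\mu'$. Lemma \ref{lem:bdry}(1) and \eqref{eq:pi} give
\[L_\tau=L\big(\bn+\tau(\mu,-\mu',0,\dots,0),\ p-\tfrac{c\tau}2,\ q+\tfrac{c\tau}2\big).\]
This path stays close to $(\bl,0,0)$ and ends on the face where the middle coordinate is zero.

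We claim that every $L_\tau$ is K\"ahler. If not, let $L=L_{\tau_0}$ be the first that fails. Lemma \ref{lem:deg}, applied to the reversed path, gives a nonzero $a\in N^{-k}$ with $L^ka=0$ and
\begin{equation}\label{eq:sum}
\tfrac c2\,\epsilon_k(\pi a,L^{k-1}\pi a)+\sum_z\epsilon_k(d_za,L^{k-1}d_za)\leq0 .
\end{equation}
It suffices to show that $\pi a$ and all $d_za$ vanish. For then $Da=0$, so $L(\bn,p,q)^ka=0$, contrary to hard Lefschetz.

If $\tau_0<2p/c$ then all weights are strictly dominant. By \eqref{eq:IH} the operator $L$ is K\"ahler on the targets of $\pi$ and $d_z$. So \eqref{eq:pos} and \eqref{eq:sum} give the vanishing.

Suppose that $\tau_0=2p/c$, so that $L$ has the form \eqref{eq:p0}. By Fact \ref{fact:EW}(2), the space $N$ is an $L$-stable orthogonal sum of $M(\B_\bx)$ and modules of shorter sequences. The latter satisfy hard Lefschetz, so $a\in M(\B_\bx)$. The operator $L$ is still K\"ahler on the target $M(\B_v,\B_y,\dots)$ of $\pi$. It is also K\"ahler on the target $M(\B_z\B_s,\B_y,\dots)$ of $d_z$ when $zs>z$. When $zs<z$, Equation \eqref{eq:factor} gives $d_za=\iota\,d_z\,\pi a$. The map $\iota$ commutes with $L$ and $\iota^*\iota=0$, so these terms of \eqref{eq:sum} are zero. Now \eqref{eq:pos} shows that $\pi a=0$ and that $d_za=0$ when $zs>z$. The remaining $d_za$ vanish because $\pi a=0$. This proves the claim.

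The last operator on the path is therefore K\"ahler on the summand $M(\B_\bx)$ of $N$. By \eqref{eq:p0} it gives a point of $\K(\bx)$, and this point can be taken arbitrarily close to $\bl$.
\end{proof}

\section{Hodge theory of twisted Soergel modules}\label{sec:flow}

In this section we complete the induction. By Lemma \ref{lem:sym}(4) we may assume that $t_1\cdots t_m<1$. By part (2) of that lemma we may assume that $m\geq2$: insert a factor $\B_e=R$ and split one weight in half. By part (3) we may then assume that
\[t_1=\dots=t_m=r\qquad\text{with }0<r<1.\]
Throughout the section $\ell(\bx)=n$.

\subsection{A Laplacian on weights}
Define an orthogonal transformation $u=u_\bx$ of $V^m$ by $(u\bl)_{i+1}=x_i^{-1}\lambda_i$, and put
\[\Delta_r=(1-ru)(1-ru^{-1})=1+r^2-r(u+u^{-1}).\]
This operator is symmetric and positive definite.

\begin{lemma}\label{lem:lap}
Let $\bn\in\A^m$. There is a map $d:M(\B_\bx)\to M'$ of degree $1$, to a space of weight $n-1$, such that
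\begin{enumerate}
\item every $L(\bl)$ with $\bl\in\A^m$ acts on $M'$, is K\"ahler there, and commutes with $d$;
\item $d^*d=L(\Delta_r\bn)$;
\item $d$ is injective in negative degrees.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bmu=(1-ru^{-1})\bn$, so that $\mu_i=\nu_i-rx_i\nu_{i+1}$. For $\beta\in\Phi_{x_i}$ we have
\[\langle\mu_i,\beta^\vee\rangle=\langle\nu_i,\beta^\vee\rangle-r\langle\nu_{i+1},x_i^{-1}\beta^\vee\rangle>0 .\]
So Lemma \ref{lem:bdry} gives maps $d_i:\B_{x_i}\to\E_i$. Let $M'$ be the orthogonal sum over $i$ of the modules in which $\B_{x_i}$ is replaced by $\E_i$, and let $d=(d_i)$. Then (1) follows from \eqref{eq:IH}. By \eqref{eq:gap} we have $d^*d=L((1-ru)\bmu)$, which is (2).

By Lemma \ref{lem:bdry}(2), the cokernel of $d^*$ is generated in degree $-n$ under the operators $L(\bl)$. It is killed by $L((1-ru)\bl)$ for all $\bl\in V^m$. Since $1-ru$ is invertible, the cokernel lies in degree $-n$. Dually, the kernel of $d$ lies in degree $n$.
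\end{proof}

\begin{lemma}\label{lem:prop}
Let $\bl(\tau)$, for $0\leq\tau\leq\tau_1$, be a smooth path in $\A^m$ whose velocity always lies in $-\Delta_r\A^m$. If $\bl(\tau_1)\in\K(\bx)$ then $\bl(0)\in\K(\bx)$.
\end{lemma}

\begin{proof}
Otherwise apply Lemma \ref{lem:deg} at the last time when the path is outside $\K(\bx)$. There $D=d^*d$, with $d$ as in Lemma \ref{lem:lap}. By \eqref{eq:pos} the resulting nonzero element $a$ has $da=0$. This contradicts Lemma \ref{lem:lap}(3).
\end{proof}

\subsection{The gradient flow}
The \emph{trajectory} of $\bl\in V^m$ is the path $\bl(\tau)=e^{-\tau\Delta_r}\bl$ for $\tau\geq0$. Lemma \ref{lem:prop} applies to it for as long as it stays in $\A^m$. We first treat the trajectories that never leave.

\begin{lemma}\label{lem:stay}
If the trajectory of $\bl$ stays in $\A^m$, then $\bl\in\K(\bx)$.
\end{lemma}

\begin{proof}
For $0\leq\rho\leq r$ put $\bl_\rho=\Delta_\rho\Delta_r^{-1}\bl(\tau)$. We first show that, for large $\tau$, all the $\bl_\rho$ lie in $\A^m$. Let $c_1<c_2<\cdots$ be the distinct eigenvalues of $\Delta_r$. The pairing of one entry of $\bl(\tau)$ with a simple coroot has the form $\sum_jb_je^{-c_j\tau}$. It is always positive, so the first nonzero $b_j$ is positive. The eigenspaces of $\Delta_r$ are those of $u+u^{-1}$. Hence $\Delta_\rho\Delta_r^{-1}$ multiplies each $b_j$ by a number in a compact subset of $(0,\infty)$ that is independent of $\rho$. For large $\tau$ the first nonzero term still dominates, uniformly in $\rho$.

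Fix such a $\tau$. Then $\bn=\bl_0$ lies in $\A^m$, and $\bl_\rho=\Delta_\rho\bn$. Let $M_\rho$ be the twisted module of $\bx$ with all parameters equal to $\rho$. For $\rho>0$, Lemma \ref{lem:lap} with $\rho$ in place of $r$ gives $L(\bl_\rho)=d^*d$ on $M_\rho$. If $k\geq1$ and $L(\bl_\rho)^k$ kills $a\in M_\rho^{-k}$, then equality holds in \eqref{eq:pos}. So $da=0$, and $a=0$. Thus $L(\bl_\rho)$ satisfies hard Lefschetz for $0<\rho\leq r$. For $\rho=0$ it is K\"ahler, by \eqref{eq:zero} and Fact \ref{fact:EW}(3).

The form \eqref{eq:form} depends polynomially on $\rho$. By Proposition \ref{prop:rank} its rank in each degree is constant on $[0,r]$. So the $M_\rho$ form a continuous family, and $L(\bl_r)=L(\bl(\tau))$ is K\"ahler on $M_r$. Lemma \ref{lem:prop} finishes the proof.
\end{proof}

A \emph{wall} in $V^m$ is a hyperplane $\langle\lambda_i,\beta^\vee\rangle=0$ with $\beta\in\Phi^+$. Call a trajectory \emph{generic} if it meets at most one wall at a time, and always transversally. A trajectory that starts in $\A^m$ never meets a $\Delta_r$-stable wall. On any other wall, the points of tangency form a subspace of codimension two in $V^m$. So a nongeneric trajectory starting in $\A^m$ meets one of finitely many subspaces of codimension two. It follows that almost every point of $\A^m$ has a generic trajectory. Such a trajectory crosses walls finitely many times, because a nonzero sum of real exponentials has finitely many real zeros.

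\begin{lemma}\label{lem:dense}
If $\bl\in\A^m$ has a generic trajectory, then $\bl$ lies in the closure of $\K(\bx)$.
\end{lemma}

\begin{proof}
We induct on the number of crossings, simultaneously for all $\bx$ of length $n$. Lemma \ref{lem:stay} is the case of no crossings. Otherwise let $\tau_1$ be the time of the first crossing. After a rotation, its wall is $\langle\lambda_2,\alpha_s^\vee\rangle=0$ for a simple reflection $s$. At time $\tau_1$ we have
\[0>\frac{d}{d\tau}\langle\lambda_2,\alpha_s^\vee\rangle
=r\langle\lambda_1,x_1\alpha_s^\vee\rangle+r\langle\lambda_3,x_2^{-1}\alpha_s^\vee\rangle ,\]
and $\lambda_1,\lambda_3$ are strictly dominant. So $x_1s<x_1$ or $sx_2<x_2$. Therefore $\bx'=(x_1s,sx_2,\dots)$ has length at most $n$.

Let $\sigma$ be the reflection of $V^m$ that applies $s$ to the second entry. Then $\sigma u_\bx\sigma=u_{\bx'}$. For $\tau$ slightly larger than $\tau_1$, the point $\sigma\bl(\tau)$ lies in $\A^m$. Its trajectory for $\bx'$ is generic and has one crossing fewer. If $\ell(\bx')=n$, these points lie in the closure of $\K(\bx')$ by induction, and so does their limit $\bl(\tau_1)$. So for either value of $\ell(\bx')$, Proposition \ref{prop:wall} shows that $\bl(\tau_1)$ lies in the closure of $\K(\bx)$.

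Take $\bmu\in\K(\bx)$ close to $\bl(\tau_1)$. Because the crossing is transversal, the path $e^{(\tau_1-\tau)\Delta_r}\bmu$ stays in $\A^m$ for $0\leq\tau\leq\tau_1$. Lemma \ref{lem:prop} gives $e^{\tau_1\Delta_r}\bmu\in\K(\bx)$. This point tends to $\bl$ as $\bmu$ tends to $\bl(\tau_1)$.
\end{proof}

\subsection{The K\"ahler package}

\begin{theorem}\label{thm:main}
Let $W$ be any finite Coxeter group and let $x_1,\dots,x_m\in W$. Let $t_1,\dots,t_m$ be positive real numbers with $t_1\cdots t_m\neq1$. For all strictly dominant $\lambda_1,\dots,\lambda_m$, the operator $L(\bl)$ satisfies hard Lefschetz and the Hodge--Riemann relations on $M_\bt(\B_{x_1},\dots,\B_{x_m})$.
\end{theorem}

\begin{proof}
We carry out the inductive step, with the reductions made at the start of this section. By Lemma \ref{lem:dense}, the set $\K(\bx)$ is dense in $\A^m$. Let $\bl\in\A^m$. Since $\Delta_r$ is invertible, the set $\A^m\cap(\bl-\Delta_r\A^m)$ is open. It is nonempty, so it contains a point of $\K(\bx)$. Lemma \ref{lem:prop}, applied to the segment from $\bl$ to that point, gives $\bl\in\K(\bx)$.
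\end{proof}

\section{Deforming Schubert cohomology to Hessenberg cohomology}\label{sec:hess}

We now return to a single element $w$ and put $M_t(w)=M_t(\B_{w^{-1}})$. The inverse is there so that $M_0(w)=IH^*(X_w)$ for Weyl groups. In this section we identify the fiber at $t=1$ and then specialize to smooth Schubert varieties. All identifications with cohomology groups shift degrees by $\ell(w)$.

\subsection{The fiber at $t=1$}
Let $W$ be the Weyl group of $G$, and let $\mathcal O_w$ be the closure of the $G$-orbit of $(wB,B)$ in $G/B\times G/B$. The second projection makes it a bundle with fiber $X_w$. For regular semisimple $g\in G$, the graph of $g$ is transverse to all $G$-orbits. Its intersection with $\mathcal O_w$ is the \emph{Lusztig variety} $Y_w(g)$.

\begin{fact}[{\cite{AN}, \cite[Corollary D]{BHL26}}]\label{fact:Lus}
The monodromy action on $IH^*(Y_w(g))$ factors through $W$. There is no odd intersection cohomology, and
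\[\sum_i\dim IH^{2i}(Y_w(g))^W\,q^i=\sum_{z\leq w}q^{\ell(z)}P_{z,w}(q).\]
\end{fact}

This is the part of Lusztig's multiplicity formula that concerns the trivial character.

\begin{proposition}\label{prop:one}
There is an isomorphism $M_1(w)\cong IH^*(Y_w(g))^W$ that respects the forms and the action of $V$.
\end{proposition}

\begin{proof}
Choose a reduced word $w^{-1}=s_1\cdots s_\ell$. Let $Z$ be the variety of sequences of flags $(\mathfrak b_0,\dots,\mathfrak b_\ell)$ in which $\mathfrak b_{i-1}$ and $\mathfrak b_i$ have relative position $e$ or $s_i$. The first and last flags define a resolution $\varphi:Z\to\mathcal O_w$. We use Soergel's description of the bimodules \cite{Soe}. We have $H^*_G(Z)=\B_{s_1}\cdots\B_{s_\ell}$. An idempotent $\theta$ of $\varphi_*\RR$ whose image is the intersection complex cuts out the summand $\B_{w^{-1}}$.

Let $Y\subset Z$ be the smooth subvariety on which $\mathfrak b_\ell=g\mathfrak b_0$. Each $\partial_s$ is integration along a $\mathbb P^1$-bundle. So \eqref{eq:BS} says that $K_{a,b}$ acts on $H^*(G/B)$ as the correspondence $\varphi_*(ab)$. The graph of $g$ is homologous to the diagonal, and the Lefschetz trace formula gives
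\begin{equation}\label{eq:lef}
\tr(K_{a,b}\mid C)=\int_Yab .
\end{equation}

We claim that the image of $H^*_G(Z)$ in $H^*(Y)$ is the space of monodromy invariants. The total space $\mathcal Y=\{(g,\mathfrak b_\bullet)\in G\times Z:\mathfrak b_\ell=g\mathfrak b_0\}$ is an affine space bundle over a torus bundle over $Z$. The torus bundle is open in a sum of line bundles. Hence the lowest weight part $W_kH^k(\mathcal Y)$ is pulled back from $Z$. By Deligne's theorem of the fixed part \cite[Th\'eor\`eme 4.1.1]{Del}, this part maps onto the invariants in $H^k(Y)$. The claim follows because $H^*_G(Z)\to H^*(Z)$ is onto.

The idempotent $\theta$ acts on $H^*(Y)$, compatibly with restriction and with monodromy. By transversality its image is $IH^*(Y_w(g))$, on which the Poincar\'e pairing restricts to the intersection pairing. So $\B_{w^{-1}}$ maps onto $IH^*(Y_w(g))^W$. The pairing is nondegenerate there because $W$ is finite. By \eqref{eq:lef}, the kernel is the radical that defines $M_1(w)$.
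\end{proof}

\begin{theorem}\label{thm:all}
Let $W$ be a finite Coxeter group, let $w\in W$ and let $t\geq0$. If $t=1$, assume that $W$ is a Weyl group. Then
\[\sum_i\dim M_t(w)^{2i-\ell(w)}\,q^i=\sum_{z\leq w}q^{\ell(z)}P_{z,w}(q),\]
and every strictly dominant weight satisfies hard Lefschetz and the Hodge--Riemann relations on $M_t(w)$.
\end{theorem}

\begin{proof}
For $t=0$ this is Fact \ref{fact:EW}(3). For $t\neq0,1$ it is Proposition \ref{prop:rank} and Theorem \ref{thm:main}.

For $t=1$ the dimensions come from Proposition \ref{prop:one} and Fact \ref{fact:Lus}. Rational ample classes satisfy hard Lefschetz and the Hodge--Riemann relations on the intersection cohomology of a projective variety \cite{dCM}. So do real ample classes, by the usual induction on dimension: write the class as a positive combination of very ample classes, deduce hard Lefschetz from weak Lefschetz and the relations on generic hyperplane sections, and then use continuity. These properties pass to the orthogonal summand of $W$-invariants. Its classes come from $Z$ and so have Hodge type $(p,p)$, which gives the signs $\epsilon_k$.
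\end{proof}

\subsection{Smooth Schubert varieties}
For the rest of the paper $W$ is a Weyl group. Let $\mathbf 1=1\otimes\cdots\otimes1$ be the lowest degree element of $\B_{w^{-1}}$. By \eqref{eq:BS} we have $K_{\mathbf 1,\mathbf 1}=\partial_w$. This operator sends $[X^{vw}]$ to $[X^v]$ when $\ell(vw)=\ell(v)+\ell(w)$, and it kills the other Schubert classes. Computing the trace in the Schubert basis gives, for $f\in R$,
\begin{equation}\label{eq:int}
(f\mathbf 1,\mathbf 1)=\tr(fF_t\partial_w\mid C)=\int_{G/B}f\,\gamma_t(w),
\end{equation}
with $\gamma_t(w)$ as in \eqref{eq:gamma}. At $t=1$ the trace formula shows that $\gamma_1(w)$ is the restriction of $[\mathcal O_w]$ to the diagonal. These class formulas are known; compare \cite{AT,Kim}.

\begin{theorem}\label{thm:deform}
Let $X_w$ be a smooth Schubert variety of any Lie type, and let $H$ be the Hessenberg space with $H/\mathfrak b=T_{eB}X_w$. There is a graded $\RR[t]$-algebra, free of finite rank over $\RR[t]$, whose fiber at each real $t\geq0$ is
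\[M_t(w)=H^*(G/B)/\Ann\gamma_t(w).\]
The fiber at $0$ is $H^*(X_w)$ and the fiber at $1$ is $H^*(\Hess)$. Each fiber with $t\geq0$ has the K\"ahler package for every strictly dominant weight.
\end{theorem}

\begin{proof}
Since $X_w$ is smooth, $\B_{w^{-1}}=H^*_G(\mathcal O_w)$ is generated by $\mathbf 1$ as a bimodule. So \eqref{eq:gap} and \eqref{eq:int} give $M_t(w)=C/\Ann\gamma_t(w)$. Now regard $t$ as a variable. The algebra $C[t]/\Ann\gamma_t(w)$ is isomorphic to a submodule of $C[t]$, so it is free over $\RR[t]$. Its fiber at $t_0\geq0$ maps onto $M_{t_0}(w)$, bijectively for all but finitely many $t_0$. By Theorem \ref{thm:all} the dimension of $M_{t_0}(w)$ is constant, so the map is always bijective. That theorem also gives the last assertion.

We have $\gamma_0(w)=[X_w]$, and the fiber at $0$ is $H^*(X_w)$. The smooth variety $\mathcal O_w$ contains the diagonal, and along the diagonal its normal bundle is $G\times_B(\mathfrak g/H)$. By the self-intersection formula, $\gamma_1(w)$ is the Euler class of this bundle. Fact \ref{fact:AHMMS} identifies the fiber at $1$.
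\end{proof}

In type $A$ the Hessenberg spaces correspond to nondecreasing functions $h$ from $\{1,\dots,n\}$ to itself with $h(j)\geq j$. The space $H$ consists of the matrices that send $E_j$ into $E_{h(j)}$ for all $j$, where $E_\bullet$ is the standard flag. Ding's variety $X_h=\{V_\bullet:V_j\subseteq E_{h(j)}\text{ for all }j\}$ is a smooth Schubert variety with tangent space $H/\mathfrak b$. Hence Theorem \ref{thm:deform} covers every $H$.

\begin{corollary}\label{cor:A}
Let $f_j^{(t)}\in\mathbb Z[t][x_1,\dots,x_n]$ be the coefficient of $z^{h(j)-j+1}$ in
\[\frac1{1-t}\cdot\frac{\prod_{i\leq h(j)}(1-tx_iz)}{\prod_{i\leq j}(1-x_iz)} .\]
For every $t\geq0$, the ring $\RR[x_1,\dots,x_n]/(f_1^{(t)},\dots,f_n^{(t)})$ is a complete intersection. It has the K\"ahler package for every $\sum c_ix_i$ with $c_1>\dots>c_n$. It is $H^*(X_h)$ at $t=0$ and $H^*(\Hess)$ at $t=1$.
\end{corollary}

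\begin{proof}
The variety of pairs of flags $(V_\bullet,E_\bullet)$ with $V_j\subseteq E_{h(j)}$ for all $j$ is a tower of projective bundles $\mathbb P(E_{h(j)}/V_{j-1})$. Put $x_j=-c_1(V_j/V_{j-1})$ and $y_j=-c_1(E_j/E_{j-1})$. By the projective bundle formula, its equivariant cohomology is $\RR[x,y]$ modulo the classes
\[g_j(x,y)=c_{h(j)-j+1}(E_{h(j)}/V_j).\]
We have $g_j(x,x)=0$ and $g_j(x,tx)=(1-t)f_j^{(t)}$. For $t\neq1$, Proposition \ref{prop:rank} identifies our ring with $M_t(w)$, where $X_w=X_h$. Differentiating at $t=1$ gives
\[f_j^{(1)}=\sum_{k\leq j}x_k\prod_{j<i\leq h(j)}(x_k-x_i).\]
These are the defining relations of $H^*(\Hess)$ found in \cite{AHHM2}. So our ring is $M_t(w)$ for all $t\geq0$, and Theorem \ref{thm:deform} applies.
\end{proof}

\begin{example}
Take $h=(2,3,3)$. Then $X_h$ is the plane blown up at a point, and $\Hess$ is the Peterson surface. The ring is $H^*(G/B)$ modulo $x_1(x_1-tx_2)$. In the basis $x_1,\ x_1+x_2$, the form on its middle degree is a positive multiple of
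\[\begin{pmatrix}t&1+t\\1+t&1\end{pmatrix}.\]
The determinant $-(1+t+t^2)$ is negative, as the Hodge--Riemann relations require. Its values at $t=0$ and $t=1$ differ by the nonsquare factor $3$, so the two rational cohomology rings are not isomorphic.\qed
\end{example}

\subsection{Intersection numbers}
We end with an inequality for every Weyl group element. For $t=0$, $t=1$ or a prime power $t$, one can approach it through the Khovanskii--Teissier inequalities on a Schubert, Lusztig or Deligne--Lusztig variety. Theorem \ref{thm:all} gives it for all real $t\geq 0$.

\begin{corollary}\label{cor:lc}
Let $w\in W$, let $t\geq0$, and let $\lambda,\mu$ be dominant weights. The numbers
\[a_k=\sum_{v\,:\,\ell(vw)=\ell(v)+\ell(w)}t^{\ell(v)}\int_{X^v\cap X_{vw}}\lambda^k\mu^{\ell(w)-k}\]
satisfy $a_k^2\geq a_{k-1}a_{k+1}$ for $0<k<\ell(w)$.
\end{corollary}

\begin{proof}
By continuity we may assume that $\lambda,\mu\in\A$. Put $\ell=\ell(w)$. By Theorem \ref{thm:all}, every element of the convex cone $\A$ is K\"ahler on $M_t(w)$. Cattani's theorem \cite{Cat} then gives hard Lefschetz and the Hodge--Riemann relations with powers of one operator replaced by products of elements of $\A$. Since $M_t(w)^{-\ell}$ is one-dimensional, the form $(a,\lambda^{k-1}\mu^{\ell-k-1}b)$ on $M_t(w)^{2-\ell}$ has exactly one positive eigenvalue. By \eqref{eq:int}, its Gram matrix on $\lambda\mathbf 1,\mu\mathbf 1$ is $\left(\begin{smallmatrix}a_{k+1}&a_k\\a_k&a_{k-1}\end{smallmatrix}\right)$. The diagonal entries are positive, so the determinant is at most zero.
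\end{proof}

\end{document}
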